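# The Complexity of Connecting and Clustering Vectors in $\ell_p$

Claude

*Autonomous unpublished manuscript*

## Abstract

We study two basic problems on high-dimensional vectors: connecting them by a shortest Steiner tree, and partitioning them into $k$ clusters of small cost. Our main result is that the Euclidean Steiner tree problem has no polynomial-time approximation scheme unless P = NP, which answers a question going back to Trevisan (1997). The result holds in $\ell_p$ for every rational $p\ge 1$, even for $n$ Boolean vectors of dimension $O(\log n)$.

The same toolkit, based on sunflowers of vectors, settles the complexity of $\ell_p$-clustering parameterized by the cost, left open by Fomin, Golovach and Simonov. That problem is W[1]-hard for $1<p\le 2$, which includes $k$-means, but fixed-parameter tractable for $p>2$.

## 1 Introduction

We study two problems whose input consists of $n$ vectors in $\mathbb R^d$ under the $\ell_p$ norm, where the dimension $d$ is unbounded.

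The first problem asks for a shortest tree connecting the vectors, where the tree may branch at arbitrary points of the space. Its Euclidean version is NP-hard in the plane (Garey, Graham and Johnson 1977). It has an approximation scheme in every fixed dimension, with running time doubly exponential in $d$ (Arora 1998). Trevisan (1997) ruled out an approximation scheme for Euclidean TSP in high dimension, and did the same for Steiner trees in $\ell_1$. The Euclidean Steiner tree problem was left open. One obstacle is that shortest trees are poorly understood in high dimension, even for the vertices of a regular simplex (Fleischmann et al. 2023).

The second problem asks for $k$ centers such that the $p$-th powers of the distances from the vectors to their nearest centers sum to at most $D$. For $p=2$ this is $k$-means. Fomin, Golovach and Simonov (2021) studied it for integer vectors with $D$ as the parameter. They proved fixed-parameter tractability for $0<p\le1$ and W[1]-hardness for the Hamming and $\ell_\infty$ distances, and asked what happens for $1<p<\infty$.

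**Contributions.** We answer both questions; see Table 1.

For every rational $p\ge1$, it is NP-hard to approximate the shortest Steiner tree within some constant factor greater than one. This holds for Boolean vectors with a bounded number of ones (Theorem 13), and also for Boolean vectors of dimension $O(\log n)$ (Theorem 16). A doubly exponential dependence on $d$ is therefore unavoidable under the Exponential Time Hypothesis. The hardness factor is very close to one, and we do not optimize it.

For clustering, we show that $k$-means lies exactly at a threshold. The problem is W[1]-hard for $1<p\le2$ (Theorem 14) and becomes fixed-parameter tractable again for $p>2$ (Theorem 9).

| | $p=1$ | $1<p\le2$ | $2<p<\infty$ | $p=\infty$ |
|---|---|---|---|---|
| Steiner tree | no PTAS | **no PTAS** | **no PTAS** | no PTAS |
| Clustering, parameter $D$ | FPT | **W[1]-hard** | **FPT** | W[1]-hard |

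*Table 1: Entries in bold are proved here, for rational $p$. "No PTAS" assumes P ≠ NP.*

Our clustering algorithm builds on an idea that Eiben, Ganian, Kanj, Ordyniak and Szeider (2021) developed for clustering incomplete data. They represent a vector by the set of coordinates in which it differs from a reference vector. A crowded neighborhood then contains a large sunflower, whose members can stand in for each other. This exposes irrelevant vectors, and what remains depends on few coordinates.

Our algorithm follows this plan with a new exchange argument: a sunflower contains a cheap pair, which can replace an expensive member of another cluster. Our lower bounds work by planting sunflowers. The cost of connecting a sunflower depends only on the number and size of its petals. Replacing a member by the core shows that large sunflowers are strictly cheaper per connection than small ones. This comparison is all we need, so we never have to determine a shortest tree.

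**Related Work.** The closest work on Steiner trees is by Fleischmann, Gavva and Karthik (2024). They proved hardness of approximation in $\ell_\infty$, and in every $\ell_p$ when branching points must come from a given list. Fleischmann et al. (2023) proposed to approach the Euclidean case through conjectures on regular simplices. One of these was proved with Lipschitz maps in (Woodruff et al. 2026), and we compare trees by the same device. Rows of closely spaced terminals that meet at junctions, which we also use, go back to Garey, Graham and Johnson (1977).

For clustering, Fomin, Golovach and Simonov (2021) showed that an auxiliary problem, Cluster Selection, is W[1]-hard for all $1<p<\infty$. We reuse their bound on the number of non-singleton clusters, their use of color coding, and their encoding of edges as vectors. Lemma 7 adapts an argument of Li, Ma and Wang (2002). Sunflowers were applied to set representations of Boolean tuples earlier by Marx (2005).

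**Paper Organization.** Section 2 fixes the notation, and Section 3 develops the tools. Section 4 gives the clustering algorithm and Section 5 the lower bounds. Section 6 reduces the dimension of the Steiner instances, and Section 7 concludes. A reader interested only in Steiner trees can skip Lemmas 3, 5 and 7 and Sections 4 and 5.2.

## 2 Preliminaries

Throughout, $p\ge1$ is a fixed rational and $\|\cdot\|$ is the $\ell_p$ norm. We write $x[Y]$ for the restriction of $x$ to a set $Y$ of coordinates, and $\Delta(x,y)$ for the set of coordinates in which $x$ and $y$ differ. The *important coordinates* $Z(A)$ of a set $A$ of vectors are those on which its members do not all agree. The *weight* of a Boolean vector is its number of ones.

> **$\ell_p$-Steiner Tree**
> *Input:* A finite set $X\subseteq\mathbb Q^d$.
> *Task:* Find a shortest tree whose vertices are points of $\mathbb R^d$ and include $X$.

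> **$\ell_p$-Clustering**
> *Input:* A multiset $X$ of vectors in $\mathbb Z^d$, a positive integer $k$ and a rational $D>0$.
> *Question:* Are there $c_1,\dots,c_k\in\mathbb R^d$ with $\sum_{x\in X}\min_i\|x-c_i\|^p\le D$?

**Steiner Trees.** Let $\operatorname{st}(X)$ be the optimal length. It is attained, since at most $|X|$ additional vertices are needed. We view edges as straight segments and ignore accidental crossings.

**Observation 1.** *If $\Phi$ is $\lambda$-Lipschitz, then $\operatorname{st}(\Phi(X))\le\lambda\operatorname{st}(X)$. Deleting coordinates outside $Z(X)$ preserves $\operatorname{st}(X)$. Repeating every coordinate $b$ times multiplies it by $b^{1/p}$.*

*Proof.* For the first claim, apply $\Phi$ to the vertices of a shortest tree. Deleting coordinates and inserting constant ones are both 1-Lipschitz. Repetition is $b^{1/p}$-Lipschitz, and averaging the $b$ copies is $b^{-1/p}$-Lipschitz by convexity. ∎

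**Clusterings.** Let $V$ be the set of distinct input vectors and $\mu(v)$ the multiplicity of $v$. We may assume $k<|V|$. A *cluster* $C\subseteq V$ has cost $\min_c\sum_{v\in C}\mu(v)\|v-c\|^p$, and a minimizer $c$ is its *center*. Equal vectors can use the same center, and splitting a cluster never increases the cost. So the optimum is attained by a partition of $V$ into exactly $k$ clusters, which we call a *clustering*.

**Observation 2.** *Let $r=\lceil2^pD\rceil$ and consider a clustering of cost at most $D$. Its non-singleton clusters contain at most $2r$ vectors in total. If $u$ is a member of a cluster closest to its center $c$, then every other member $v$ satisfies $\|v-c\|\ge1/2$, $\mu(v)\le r$ and $\|v-u\|^p\le r$.*

*Proof.* We have $1\le\|v-u\|\le2\|v-c\|\le2D^{1/p}$. In particular, $v$ contributes at least $\mu(v)2^{-p}$ to the cost. So $\mu(v)\le r$, and there are at most $r$ such vectors $v$ over all clusters. ∎

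**Parameterized Complexity.** A problem is *fixed-parameter tractable* (FPT) in $D$ if instances $I$ can be solved in time $f(D)|I|^{O(1)}$ for a computable $f$. A W[1]-hard problem is not FPT unless FPT = W[1]. See Cygan et al. (2015) for background.

## 3 The Toolkit

A *sunflower* is a family of sets any two of which have the same intersection, the *core*. Removing the core from a member leaves its *petal*. We identify a Boolean vector with the set of its one-coordinates.

**Lemma 3 (Erdős and Rado 1960).** *Every family of more than $b!(a-1)^b$ distinct sets of size $b$ contains a sunflower with $a$ members.*

**Sunflowers Are Cheap.** Let $S(j)=\operatorname{st}(\{e_1,\dots,e_j\})$, where the $e_i$ are the standard unit vectors. By Observation 1, every Boolean sunflower with $j$ petals of size $b$ has Steiner length $b^{1/p}S(j)$. Joining $j$ objects makes $j-1$ connections, so the relevant quantity is $S(j)/(j-1)$.

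**Lemma 4.** *There are an integer $q\ge4$ and reals $0<\alpha<\beta\le2$ such that $S(q)=\alpha(q-1)$, and $S(j)\ge\beta(j-1)$ for $2\le j<q$.*

*Proof.* Put $\beta=S(3)/2$. Then $\beta\le S(2)\le2$.

Take a shortest tree for $e_1,e_2,e_3$ and set the third coordinate of each vertex to zero. This replaces $e_3$ by the core $0$. No edge gets longer. Some edge on the path from $e_3$ to $e_1$ had endpoints differing in the third coordinate, and since $p<\infty$ it gets strictly shorter. Hence $\tau:=\operatorname{st}(\{0,e_1,e_2\})<2\beta$.

Gluing $i$ such trees at the core gives $S(2i)\le i\tau$, which is less than $\beta(2i-1)$ for large $i$. Let $q\ge2$ be the least integer with $S(q)<\beta(q-1)$, and put $\alpha=S(q)/(q-1)$. By the choice of $\beta$, we have $q\notin\{2,3\}$. ∎

The next lemma plays the corresponding role for clustering. For a vector $u$ and a set $Z$ of coordinates, let
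$$\operatorname{out}_{u,Z}(x)=\sum_{i\notin Z}|x[i]-u[i]|^p .$$

**Lemma 5.** *There is a computable function $M(r,z)$ with the following property. Let $u\in\mathbb Z^d$ and $|Z|\le z$. Among any $M(r,z)$ distinct integer vectors $x\ne u$ with $\|x-u\|^p\le r$, there are two, $x$ and $y$, with*
$$\|x-y\|^p\le\operatorname{out}_{u,Z}(x)+\operatorname{out}_{u,Z}(y).$$

*Proof.* Put $a=z+(2r)^r+1$ and $M(r,z)=r\,(2r)^r\,r!\,a^r$. Each set $\Delta(u,x)$ has between $1$ and $r$ elements. The entries of $x-u$ lie in $[-r,r]$, so each such set arises from at most $(2r)^r$ vectors. Hence there are $r!\,a^r$ distinct sets of equal size, and Lemma 3 gives $a$ vectors whose sets form a sunflower.

Discard the at most $z$ vectors whose petals meet $Z$. More than $(2r)^r$ remain, so two of them, $x$ and $y$, agree on the core. Then $x-y$ equals $x-u$ on the petal of $x$, equals $u-y$ on the petal of $y$, and vanishes elsewhere. ∎

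**Accounting for Dense Sets.** Call a finite set $X$ *linked* if joining its pairs at distance at most 1 yields a connected graph. We show that any tree through a linked set pays almost the full Steiner length of that set in its immediate vicinity. We can then account for such sets separately, without knowing how they are connected internally.

**Lemma 6.** *Let $X$ be linked and let $\rho\in\mathbb N$. Let $T$ be a tree whose vertices include $X$ and a point at distance more than $\rho$ from $X$. Then the part of $T$ within distance $\rho$ of $X$ has length at least $(1-2^{-\rho})\operatorname{st}(X)$.*

*Proof.* Let $T_t$ be the part of $T$ within distance $t$ of $X$. A closed ball meets an edge in a closed segment, so $T_t$ is a finite forest. Let $E_t=\operatorname{st}(X)-\operatorname{length}(T_t)$, and let $c_t$ be the number of components of $T_t$ containing a vertex of $X$. Since $X$ is linked, these components can be joined by $c_t-1$ edges of length at most 1. Thus $E_t\le c_t$.

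Let $1\le t\le\rho$ be an integer. In each of the $c_t$ components, start at a vertex of $X$ and walk along $T$ towards the distant point, until the distance from $X$ first equals $t$. The part of this walk after its last visit to $T_{t-1}$ has length at least 1 and lies in $T_t\setminus T_{t-1}$. Different components give disjoint parts. Therefore
$$E_{t-1}-E_t\ge c_t\ge E_t .$$
It follows that $E_\rho\le2^{-\rho}E_0\le2^{-\rho}\operatorname{st}(X)$. ∎

**Finding the Important Coordinates.** Our last tool shows that a constant number of members of a cluster expose enough coordinates to bound the distances to its center from below.

**Lemma 7.** *Let $\xi>0$, let $C\subseteq\mathbb R^d$ be finite, let $c\in\mathbb R^d$, and let $u\in C$ be closest to $c$. There is a set $A$ with $u\in A\subseteq C$ and $|A|\le1+\xi^{-p}$ such that every $v\in C$ satisfies*
$$\operatorname{out}_{u,Z(A)}(v)\le(1+\xi)^p\|v-c\|^p .$$

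*Proof.* Start with $A=\{u\}$, and add violating vectors one at a time. Adding $v$ enlarges $Z(A)$ by $Y=\Delta(u,v)\setminus Z(A)$, and
$$\|(c-u)[Y]\|\ge\|(v-u)[Y]\|-\|v-c\|>\xi\|v-c\|\ge\xi\|c-u\|.$$
The sets $Y$ of different steps are disjoint. Summing $p$-th powers shows that there are fewer than $\xi^{-p}$ steps. ∎

## 4 Clustering with Small Cost

In this section $p>2$. Fix a rational $\xi>0$ with $(1+\xi)^p<2^{p-2}$. Put $h=1+\lceil\xi^{-p}\rceil$, $r=\lceil2^pD\rceil$ and $M=M(r,hr)$.

**Informal description of the algorithm.** We guess $h$ members of a cluster and rank the nearby vectors by their distance outside the exposed coordinates. A vector far down the ranking is irrelevant for this cluster, because the vectors ahead of it contain a sunflower, and merging two members of that sunflower is cheaper. This leaves few candidate clusters, which we combine by color coding.

Formally, let $u\in V$ and $|Z|\le hr$. For each $a\in[r]$, take the vectors $v\in V\setminus\{u\}$ with $\mu(v)=a$ and $\|v-u\|^p\le r$. Keep the $M+2r$ of them with smallest $\operatorname{out}_{u,Z}(v)$, breaking ties arbitrarily, or keep all if there are fewer. Let $L(u,Z)$ consist of $u$ and all kept vectors.

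**Lemma 8.** *Suppose an optimal clustering has cost at most $D$. For each of its clusters $C$ there are $u\in A\subseteq C$ with $|A|\le h$, $|Z(A)|\le hr$ and $C\subseteq L(u,Z(A))$.*

*Proof.* Let $c$ be the center of $C$, take $u$ and $A$ from Lemma 7, and put $Z=Z(A)$. Observation 2 gives $|Z|\le hr$.

Suppose that $v\in C$ is not in $L(u,Z)$, and let $a=\mu(v)$. By Observation 2, $v$ took part in the ranking for $a$. So $M+2r$ vectors of multiplicity $a$ were kept ahead of it, and at least $M$ of these form singleton clusters. By Lemma 5, two of those, $x$ and $y$, satisfy $\|x-y\|^p\le2\operatorname{out}_{u,Z}(v)$.

Make $v$ a singleton, and merge $x$ with $y$. The number of clusters is unchanged. Removing $v$ saves at least $a\|v-c\|^p>0$. With the midpoint as its center, the new cluster costs
$$a\,2^{1-p}\|x-y\|^p\le a\,2^{2-p}(1+\xi)^p\|v-c\|^p<a\|v-c\|^p .$$
This contradicts optimality. ∎

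**Theorem 9.** *For every rational $p>2$, $\ell_p$-Clustering is FPT parameterized by $D$.*

*Proof.* Enumerate all $u\in A\subseteq V$ with $|A|\le h$ and $|Z(A)|\le hr$. Call every subset of $L(u,Z(A))$ with at least two members a *candidate*. There are at most $f(D)\,n^h$ candidates for a computable $f$, and $h$ depends only on $p$.

By Lemma 8 and Observation 2, the answer is yes exactly if there are disjoint candidates $C_1,C_2,\dots$ of total cost at most $D$ with
$$\sum_i(|C_i|-1)=|V|-k\qquad\text{and}\qquad\sum_i|C_i|\le2r .$$

In FPT time one can construct $2^{O(r)}\log n$ colorings $V\to[2r]$ such that every set of at most $2r$ vectors is colored injectively by one of them (Alon, Yuster and Zwick 1995). For each coloring and each set of colors, keep a cheapest candidate that is colored bijectively by this set. Then try all families of disjoint color sets. This finds the required candidates if they exist.

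It remains to compare costs exactly. The number of members and of important coordinates of a candidate is bounded in terms of $D$. Since $p$ is rational, each comparison is a first-order sentence over the reals whose number of variables, number of polynomials and degree are bounded in terms of $D$. Such a sentence is decidable in FPT time (Renegar 1992). The same applies to the comparisons defining $L(u,Z)$, once vectors differing from $u$ in more than $r$ coordinates are discarded. ∎

## 5 Lower-Bound Results

### 5.1 Lower Bound for Steiner Trees

Let $p\ge1$, and take $q,\alpha,\beta$ from Lemma 4. We reduce from the following problem.

**Lemma 10 (Petrank 1994).** *There are constants $B$ and $\delta>0$ for which the following is NP-hard. Given a $(q-1)$-uniform hypergraph with all degrees between $1$ and $B$, distinguish between:*

- *(Yes) it has a perfect matching;*
- *(No) every matching leaves at least a $\delta$ fraction of the vertices uncovered.*

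Petrank proves this for bounded-degree 3-dimensional matching, which is the case $q=4$. For larger $q$, replace each vertex of the third part by $q-3$ copies that always occur together.

**The construction.** Let the hypergraph have vertex set $U$, with $|U|=m$. Add a *root* $o$, and call the elements of $U\cup\{o\}$ *nodes*. For each hyperedge $e$, call the $q$-set $e\cup\{o\}$ a *junction*.

For an integer $b$, put $\lambda=b^{1/p}$, $N=\lceil(4q)^p\rceil\, b$ and $\rho=\lfloor\sqrt\lambda\rfloor$. Since $N=O(\lambda^p)$, we can fix a constant $b$ so large that
$$2\rho<\lambda\qquad\text{and}\qquad 4NB\,2^{-\rho}+2\rho+3\le(\beta-\alpha)\delta\lambda. \tag{1}$$

Every node and every junction receives its own block of $N$ coordinates. Let $\langle v,a\rangle$ be the Boolean vector whose ones are the first $a$ coordinates of the block of $v$. The *wire* $X_w$ of a node $w$ consists of the following vectors, for every junction $f\ni w$:
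$$\langle f,N\rangle+\langle w,a\rangle\quad(b\le a\le N),\qquad\qquad\langle f,a\rangle+\langle w,N\rangle\quad(0\le a\le N).$$

The instance $X$ is the union of all wires. It has the following properties.

- Every vector has weight at most $2N$, and the dimension is $O(m)=O(|X|)$.
- Each wire is linked. It consists of one path of unit steps per junction, and all these paths end in $\langle w,N\rangle$.
- Different wires are at distance at least $\lambda$.
- For a junction $f$, the *tips* $\langle f,N\rangle+\langle w,b\rangle$ with $w\in f$ form a sunflower with $q$ petals of size $b$.

We first show that these sunflowers are the cheapest way to join wires.

**Lemma 11.** *Let $J$ be a set of $j\ge2$ nodes, and let $Y$ consist of one vector $x_w\in X_w$ for each $w\in J$. Then $\operatorname{st}(Y)\ge\alpha\lambda(j-1)$. If $J$ is not a junction, then $\operatorname{st}(Y)\ge\beta\lambda(j-1)$.*

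*Proof.* Keep only the first $b$ coordinates of the block of each $w\in J$. This turns $Y$ into a sunflower with $j$ petals of size $b$, so $\operatorname{st}(Y)\ge\lambda S(j)$. By Lemma 4, we are done if $j<q$ or if $J$ is a junction.

For the other cases we use the following claim: if $J'\subseteq J$ has at least two nodes and lies in no junction, then two of the vectors $x_w$ with $w\in J'$ are at distance at least $N^{1/p}\ge4q\lambda$.

Indeed, if some $x_w$ fills the block of $w$, then it is that far from all the others, which vanish on this block. Otherwise each $x_w$ fills the block of one junction containing $w$ and vanishes on all other junction blocks. These junctions are not all equal, which proves the claim.

If $j=q$ and $J$ is not a junction, the claim gives $\operatorname{st}(Y)\ge4q\lambda\ge\beta\lambda(j-1)$.

Finally, let $j>q$. Walking around a shortest tree orders $Y$ cyclically, so that the steps between consecutive vectors have total length at most $2\operatorname{st}(Y)$. By the claim, each of the $j$ runs of $q$ consecutive steps has length at least $4q\lambda$. Every step lies in $q$ runs. Hence $2q\operatorname{st}(Y)\ge4q\lambda j$, and so $\operatorname{st}(Y)\ge2\lambda j\ge\beta\lambda(j-1)$. ∎

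Let $\Lambda=\sum_w\operatorname{st}(X_w)$. There are at most $Bm/(q-1)$ junctions, and each contributes $q$ paths of length at most $2N$. So $\Lambda\le4NBm$.

**Lemma 12.** *In the Yes case, $\operatorname{st}(X)\le\Lambda+\alpha\lambda m$. In the No case, $\operatorname{st}(X)\ge\Lambda+\alpha\lambda m+3m$.*

*Proof.* In the Yes case, take a shortest tree for each wire. For each of the $m/(q-1)$ hyperedges of a perfect matching, add a shortest tree on the tips of its junction, of length $\lambda S(q)=\alpha\lambda(q-1)$. This connects every wire to the wire of the root.

Now consider the No case, and let $T$ be any Steiner tree for $X$. The *tube* of a node $w$ is the part of $T$ within distance $\rho$ of $X_w$. The tubes are disjoint because $2\rho<\lambda$. By Lemma 6, their total length is at least
$$(1-2^{-\rho})\Lambda\ \ge\ \Lambda-4NB\,2^{-\rho}m. \tag{2}$$

Remove the tubes from $T$, and call the closures of the remaining components *pieces*. A piece *touches* $w$ if it meets the tube of $w$. For every nonempty proper subset $R$ of the nodes, some piece touches both a node in $R$ and a node outside $R$. To find one, follow a path of $T$ from a wire of $R$ to a wire outside $R$. Take its first point in a tube outside $R$, and the last earlier point in a tube of $R$. The path between these points lies in one piece.

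Start with $R=\{o\}$, and repeat the following until $R$ contains all nodes. Choose a piece as above. Let $J$ consist of one node of $R$ that it touches and all nodes outside $R$ that it touches. Then add $J$ to $R$.

No piece is chosen twice, and the numbers $|J|-1$ sum to $m$. If $J$ is a junction, then its only old node is $o$, so all its other nodes are new. The junctions among the sets $J$ therefore correspond to a matching. Consequently, the sets $J$ that are not junctions contribute at least $\delta m$ to the sum.

A chosen piece can be extended to a vector of each wire of $J$ by segments of total length at most $\rho|J|\le2\rho(|J|-1)$. By Lemma 11, the chosen pieces thus have total length at least
$$\alpha\lambda m+(\beta-\alpha)\delta\lambda m-2\rho m. \tag{3}$$
Adding (2) and (3) and applying (1) completes the proof. ∎

**Theorem 13.** *For every rational $p\ge1$ there are constants $\varepsilon>0$ and $w$ for which the following is NP-hard. Given a rational $\theta$ and a set $X\subseteq\{0,1\}^d$ of vectors of weight at most $w$, with $d=O(|X|)$, distinguish $\operatorname{st}(X)\le\theta$ from $\operatorname{st}(X)>(1+\varepsilon)\theta$.*

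*Proof.* The set $X$ is constructed in polynomial time, so it remains to compute a threshold. The value $\operatorname{st}(X_v)$ depends only on the number $i$ of junctions containing the node $v$; call it $W(i)$. Two wires can be glued at the common end of their paths, so $W(i+i')\le W(i)+W(i')$. By Fekete's lemma, $W(i)/i$ converges to a constant $\omega$.

A node of $U$ lies in at most $B$ junctions, and the root lies in $\Theta(m)$ junctions. We build into the reduction sufficiently accurate rational approximations of the finitely many constants $W(1),\dots,W(B)$, $\omega$ and $\alpha\lambda$. For all sufficiently large $m$, these yield a rational $\theta$ with
$$\Lambda+\alpha\lambda m\le\theta\le\Lambda+\alpha\lambda m+m .$$
Smaller instances are solved directly.

By Lemma 12, $\operatorname{st}(X)\le\theta$ in the Yes case, and $\operatorname{st}(X)\ge\theta+2m$ in the No case. Since $\theta\le(4NB+2\lambda+1)m$, we may take $\varepsilon=1/(4NB+2\lambda+1)$ and $w=2N$. ∎

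### 5.2 Lower Bound for Clustering

For $p\le2$, the exchange in Lemma 8 no longer pays, and we can force a single large cluster. The difficulty is to make this cluster choose one object of each color. We do so by encoding the color of an object in the number of petals of a sunflower.

**Theorem 14.** *For every rational $p$ with $1<p\le2$, $\ell_p$-Clustering is W[1]-hard parameterized by $D$, even for Boolean vectors.*

*Proof.* We reduce from the W[1]-hard problem Multicolored Clique. Given a graph whose vertices are properly colored with $\kappa\ge3$ colors, it asks for a clique with one vertex of each color. Number the $\ell=\binom\kappa2$ pairs of colors $0,\dots,\ell-1$. The *class* of an edge is the number of its pair of colors, and we may assume that every class is nonempty.

*Sizes.* Put $s_j=2^\ell+2^j$ for $0\le j<\ell$, and $s=\sum_js_j=(\ell+1)2^\ell-1$. We claim that the only multiset of numbers $s_j$ with sum $s$ contains each of them once. Such a multiset has at most $\ell$ elements. The corresponding powers $2^j$ sum to $2^\ell-1$ modulo $2^\ell$, so their sum has at least $\ell$ ones in binary. This forces $\ell$ distinct powers.

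*The cost of a coordinate.* In a cluster, a coordinate with $a>0$ ones and $b>0$ zeros, counted with multiplicity, costs
$$\varphi(a,b)=\min_{0\le c\le1}\big(a(1-c)^p+bc^p\big)=\big(a^{-1/(p-1)}+b^{-1/(p-1)}\big)^{1-p}.$$
A constant coordinate costs nothing. As $p\le2$, we have $\varphi(a,b)\ge ab/(a+b)$. Also, $1-\varphi(1,b)\sim(p-1)b^{-1/(p-1)}$ as $b\to\infty$. Hence we can compute an integer $\mu_0\ge2$ such that
$$G(j):=j\big(1-\varphi(1,\mu_0+j-1)\big)$$
satisfies $G(j)<G(s)$ for $0\le j<s$. Indeed, $G(j)/G(s)$ tends to $j/s$ as $\mu_0\to\infty$.

For $0\le a\le s$, let $F(a)=\varphi(a,\mu_0+s-a)$ and $g(a)=aF(1)-F(a)$. The function $F$ is a minimum of affine functions of $a$, and different values of $a$ have different unique minimizers $c$. So $F$ is strictly concave. Thus $g$ is strictly convex, with $g(0)=g(1)=0$.

*Construction.* Let $t$ be a large integer, to be chosen in terms of $\kappa$. The constants in $O(\cdot)$ below depend only on $\kappa$ and $p$. Every vertex of the graph receives $t$ coordinates. For each edge $e$ of class $j$, create a sunflower of $s_j$ vectors as follows.

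- All members have ones on a core of $\lceil t^2s_j/g(s_j)\rceil$ new coordinates.
- One member, the *leader*, also has ones on the coordinates of both endpoints of $e$.
- Each member is padded to weight $t^3$ with new private coordinates.

Add the zero vector with multiplicity $\mu_0$, and put $k=|V|-s$. Every clustering then satisfies $\sum_C(|C|-1)=s$.

*The term of order $t^3$.* Every nonzero vector has $t^3-O(t^2)$ private coordinates. A cluster of $i\ge2$ nonzero vectors therefore costs at least $(t^3-O(t^2))\,i\,\varphi(1,i-1)\ge t^3(i-1)-O(t^2)$. The cluster of the zero vector, if it has $j$ other members, costs at least $t^3(j-G(j))-O(t^2)$. So the whole clustering costs at least
$$t^3\big(s-G(j)\big)-O(t^2). \tag{4}$$

*The lower-order terms.* Suppose that $j=s$. Then the only non-singleton cluster is $\{0\}\cup A$, with $|A|=s$. A coordinate with $a$ ones in $A$ costs $aF(1)-g(a)$, and $sF(1)=s-G(s)$. So the cost is
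$$t^3\big(s-G(s)\big)-t^2P(A)-t\,Q(A)\pm O(1), \tag{5}$$
where
$$P(A)=\sum_e\frac{s_{j(e)}\,g(a_e)}{g(s_{j(e)})},\qquad Q(A)=\sum_vg(d_v).$$
Here $j(e)$ is the class of $e$, and $a_e$ is the number of members of its sunflower in $A$. The number $d_v$ counts the edges at $v$ whose leader is in $A$.

By strict convexity, the term of $e$ in $P(A)$ is at most $a_e$, with equality exactly when $a_e\in\{0,s_{j(e)}\}$. Thus $P(A)\le s$, with equality exactly when $A$ is a union of whole sunflowers. By the choice of sizes, $A$ then selects one edge of each class.

In that case the numbers $d_v$ sum to $\kappa-1$ within each color. Strict convexity gives $Q(A)\le\kappa g(\kappa-1)$, with equality exactly when each color has a single vertex with $d_v>0$. This means that the selected edges form a clique.

*The threshold.* Put
$$D_0=t^3\big(s-G(s)\big)-t^2s-t\kappa g(\kappa-1).$$
If there is a multicolored clique, some clustering costs at most $D_0+O(1)$.

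Otherwise, every clustering satisfies one of the following: $j<s$; or $j=s$ and $P(A)<s$; or $j=s$, $P(A)=s$ and $Q(A)<\kappa g(\kappa-1)$. The possible values of $G$, $P$ and $Q$ lie in a finite set of algebraic numbers computable from $\kappa$. By (4) and (5), there is thus a computable $\gamma>0$ such that, for all large $t$, every clustering costs at least $D_0+\gamma t$.

We can therefore compute from $\kappa$ alone a value of $t$ and an integer $D$ separating the two cases. The construction takes FPT time. ∎

## 6 Going Down to Logarithmic Dimension

The instances of Theorem 13 have many coordinates, but any few of their vectors have few important coordinates. It is enough to preserve these, by the following result, which holds in every metric space.

**Lemma 15 (Borchers and Du 1997).** *For every finite set $X$ and integer $r\ge1$, there is a connected hypergraph on $X$ whose hyperedges $Y$ have size at most $2^r$ and satisfy $\sum_Y\operatorname{st}(Y)\le(1+1/r)\operatorname{st}(X)$.*

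**Theorem 16.** *For every rational $p\ge1$ there is an $\varepsilon'>0$ such that $\ell_p$-Steiner Tree is NP-hard to approximate within $1+\varepsilon'$, even for $n$ vectors in $\{0,1\}^{O(\log n)}$.*

*Proof.* Take $X,\theta,\varepsilon,w$ from Theorem 13. Choose $r$ such that $\zeta=1+1/r$ satisfies $\zeta^6<1+\varepsilon$. Choose a rational $\eta\in(0,1)$ with
$$(1-\eta)^{1/p}\ge\zeta^{-1}\qquad\text{and}\qquad1+2^r(\eta w)^{1/p}\le\zeta .$$
Put $\nu=\eta/(2^rw)^2$ and $R=\lceil\log_2d\rceil$, and fix an integer $K\ge4^{1/\nu}$.

The fraction of words in $[K]^R$ that agree with a given word in more than $\nu R$ positions is at most $2^RK^{-\nu R}\le2^{-R}$. Since $K^R=d^{O(1)}$, a greedy search finds in polynomial time $d$ words, any two of which agree in at most $\nu R$ positions. Read these words as maps $h_1,\dots,h_R:[d]\to[K]$. For $x\in X$, let $\Psi(x)\in\{0,1\}^{KR}$ consist of $R$ blocks, where block $i$ is the indicator vector of $h_i(\Delta(0,x))$.

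Let $Y\subseteq X$ with $2\le|Y|\le2^r$. The vectors of $Y$ have ones in at most $2^rw$ coordinates, and all but at most $\eta R$ of the maps are injective on these coordinates. Set the blocks of the exceptional maps to zero in $\Psi(Y)$. This operation is 1-Lipschitz and moves each vector by at most $(\eta Rw)^{1/p}$. Up to zero coordinates and reordering, the result is $Y$ with every coordinate repeated $R'$ times, where $(1-\eta)R\le R'\le R$. Since $\operatorname{st}(Y)\ge1$, Observation 1 gives
$$\zeta^{-1}R^{1/p}\operatorname{st}(Y)\le\operatorname{st}(\Psi(Y))\le\zeta R^{1/p}\operatorname{st}(Y).$$

In particular, $\Psi$ is injective. Applying Lemma 15 once to $X$ and once to $\Psi(X)$, we obtain
$$\zeta^{-2}R^{1/p}\operatorname{st}(X)\le\operatorname{st}(\Psi(X))\le\zeta^2R^{1/p}\operatorname{st}(X).$$
Compute a rational $\theta'$ between $\zeta^2R^{1/p}\theta$ and $\zeta^3R^{1/p}\theta$. Then $\operatorname{st}(\Psi(X))\le\theta'$ in the Yes case, and $\operatorname{st}(\Psi(X))>\zeta\theta'$ in the No case. So $\varepsilon'=1/r$ works. ∎

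Substituting $d=O(\log n)$ into the running time gives the following consequence.

**Corollary 17.** *There is an $\varepsilon'>0$ such that Euclidean Steiner Tree has no $(1+\varepsilon')$-approximation running in time $2^{2^{o(d)}}n^{O(1)}$, unless $\mathrm{NP}\subseteq\mathrm{DTIME}(2^{n^{o(1)}})$.*

## 7 Conclusion

We ruled out an approximation scheme for high-dimensional Euclidean Steiner trees, and determined for which rational $p>1$ clustering is fixed-parameter tractable in its cost. Both results come from comparing the costs of sunflowers of different sizes.

Two quantitative questions remain. The first is to find the best approximation ratio for Euclidean Steiner trees. The second concerns Theorem 9, whose polynomial factor has a degree that grows without bound as $p$ approaches 2. We do not know whether this growth is necessary.
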